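# The Auslander–Reiten translate over tame algebras: bricks, middle terms and complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that over any tame algebra the Auslander–Reiten translate changes the dimension of an indecomposable module $M$ by $O(\sqrt{\dim M})$, and by a bounded amount if $M$ is a brick. We deduce the second brick Brauer–Thrall conjecture and Demonet's conjecture for all tame algebras. We also deduce Brenner's conjecture that almost split sequences over tame algebras have at most five middle terms, and Rickard's assertion that tame self-injective algebras have complexity at most two. For tame algebras without loops, we show that every regular component is a tube, $\mathbb ZA_\infty^\infty$ or $\mathbb ZD_\infty$.

## 1. Introduction

Assem, Brüstle, Charbonneau-Jodoin and Plamondon [ABCP] attach a gentle algebra to a triangulated surface, and identify strings with curves and bands with closed curves. Two features of this model are geometrically natural. First, the translate $\tau$ only moves the endpoints of a curve [BZ], so it barely changes a large module. Second, a surface with infinitely many arcs has an essential simple closed curve, so infinitely many $\tau$-rigid modules force a one-parameter family of bricks (see [Pl] for all gentle algebras).

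We show that both features follow from tameness alone.

**Conventions.** The field $k$ is algebraically closed, of any characteristic. The algebra $A$ is basic and finite-dimensional, with a complete set of primitive orthogonal idempotents $e_1,\dots,e_n$ and Loewy length $L$. Modules are finite-dimensional left modules. "Tame" includes representation-finite.

We write $|M|=\dim_kM$, and $\hom$ and $\operatorname{ext}$ for the dimensions of $\operatorname{Hom}_A$ and $\operatorname{Ext}_A$. We write $D$ for $k$-duality and $\nu$ for the Nakayama functor. For indecomposable $M$, let $\ell(M)$ be the least $\ell$ with $(\operatorname{rad}\operatorname{End}M)^\ell=0$. Thus $M$ is a *brick* exactly when $\ell(M)=1$.

### The main estimate

Crawley-Boevey [CB, Theorem D] proved that over a tame algebra, in each dimension, all but finitely many indecomposables satisfy $\tau M\cong M$. A converse is announced in the recent preprint [X]. His theorem says nothing about the exceptions, which over a surface algebra are string modules. The following estimate covers every indecomposable.

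**Theorem A.** *Let $A$ be tame, $M$ indecomposable and $X$ any module. Then:*

1. $\hom(X,\tau M)\le \hom(X,M)+2L|X|\sqrt{\ell(M)}$.
2. $\bigl|\dim e_i\tau M-\dim e_iM\bigr|\le 2L|A|\sqrt{\ell(M)}$ *for every $i$.*
3. $\sqrt{\hom(X,\tau M)}\le\sqrt{\hom(X,M)}+2|X|$.
4. $|\tau^{\pm j}M|\le\bigl(\sqrt{|M|}+2|A|j\bigr)^2$ *for every $j\ge0$.*

### Bricks

An algebra has infinitely many bricks if and only if it is $\tau$-tilting infinite [DIJ]. Three conjectures concern such algebras:

* The *second brick Brauer–Thrall conjecture*, due to Mousavand and to Schroll–Treffinger–Valdivieso, predicts infinitely many bricks of one dimension (see [MP1]).
* *Demonet's conjecture* [De, Question 3.49] predicts a lattice point outside the $g$-vector fan.
* *Enomoto's conjecture* predicts an infinite set of pairwise Hom-orthogonal bricks (see [As]).

The first was known for special biserial algebras [STV], for algebras whose Krull–Gabriel dimension is defined [Sc], and for further classes surveyed in [MP1]. Demonet's conjecture implies the other two. This was shown by Pfeifer [Pf] for a class containing the tame algebras, and by Mousavand–Paquette [MP2] in general. All three remained open for tame algebras.

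**Theorem B.** *For a tame algebra $A$ the following are equivalent.*

1. *$A$ has infinitely many bricks.*
2. *Some lattice point lies outside the $g$-vector fan of $A$.*
3. *For some integral weight $\theta$, there are infinitely many $\theta$-stable modules of one dimension vector.*
4. *$A$ has an infinite set of pairwise Hom-orthogonal bricks.*

*Moreover, these conditions hold as soon as $A$ has one brick whose dimension exceeds a constant depending only on $|A|$.*

### Almost split sequences

Over a representation-finite algebra, an almost split sequence has at most four indecomposable middle terms [BB]. Brenner conjectured the bound five for tame algebras. This was known when the middle terms are directing [PT] and for cycle-finite algebras [PT, MPS]. It also follows from [Li] when the sequence lies on an oriented cycle of the Auslander–Reiten quiver, or between a projective and an injective. We prove the full conjecture, as formulated in [PT].

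**Theorem C.** *Let $0\to X\to\bigoplus_{i=1}^rY_i\to Z\to0$ be an almost split sequence over a tame algebra, with all $Y_i$ indecomposable. Then $r\le5$. If $r=5$, exactly one $Y_i$ is projective-injective.*

### Complexity

The next statement was published by Rickard [Ri], but its proof is flawed (see [Fa]). It was recovered for blocks of finite group schemes [Fa], and under finite generation hypotheses on cohomology [BS, FW]. We need no such hypothesis.

**Theorem D.** *Every module $M$ over a tame self-injective algebra has complexity at most two, that is, $|\Omega^jM|=O(j)$.*

### Regular components

It has long been expected that the regular components of a tame algebra are tubes, $\mathbb ZA_\infty^\infty$ or $\mathbb ZD_\infty$. The question is usually attributed to Ringel. Zhang [Zh1] restricted the possible shapes under a hypothesis on the growth of $\tau$-orbits. Theorem A supplies the growth bound.

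**Theorem E.** *Let $A$ be tame.*

1. *If $S$ is simple with $\operatorname{Ext}^1(S,S)=0$, then $|\hom(S,\tau M)-\hom(S,M)|\le4$ for every indecomposable $M$.*
2. *Every regular Auslander–Reiten component is a stable tube, $\mathbb ZA_\infty^\infty$, $\mathbb ZD_\infty$ or $\mathbb ZA_\infty$.*
3. *If the quiver of $A$ has no loops, then $\mathbb ZA_\infty$ does not occur.*

We do not settle the brick conjectures for wild algebras, and we do not exclude $\mathbb ZA_\infty$ for tame algebras with loops.

**Method.** If $\tau M$ were much larger than $M$, extensions of $M^b$ would depend on quadratically many parameters as $b\to\infty$, which tameness forbids. Parameter counts for tame algebras are classical [dlP], but a direct count loses $\dim\operatorname{End}(M^b)$ parameters. We instead count modules together with an endomorphism, as in proofs of Kac's theorem, and let that endomorphism range over the radical of $\operatorname{End}(M^b)$. The loss then drops to $b^2$.

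## 2. Preliminaries

Let $y:Q_1\to Q_0$ be a map of projective modules. The natural isomorphism $D\operatorname{Hom}(Q_i,V)\cong\operatorname{Hom}(V,\nu Q_i)$ gives
$$D\operatorname{Coker}\operatorname{Hom}(y,V)\cong\operatorname{Hom}(V,\operatorname{Ker}\nu y).\tag{2.1}$$
Consequently
$$\hom(Q_0,V)-\hom(Q_1,V)=\hom(\operatorname{Coker}y,V)-\hom(V,\operatorname{Ker}\nu y).\tag{2.2}$$
If $y$ is a minimal projective presentation of $M$, then $\operatorname{Ker}\nu y=\tau M$.

Let $\operatorname{mod}_A(d)$ be the variety of $A$-module structures on $k^d$. Over a tame algebra, the indecomposables of each dimension are covered by finitely many families with at most one parameter. A $d$-dimensional module has at most $d$ indecomposable summands. Hence:

> **(T)** For every $d$, some constructible subset $Y_d\subseteq\operatorname{mod}_A(d)$ of dimension at most $d$ meets every isomorphism class.

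Tameness passes to quotient algebras and to the opposite algebra.

**Lemma 2.1.** *Let $A$ be tame. Let $\Gamma$ be a finite-dimensional algebra whose unit group acts on a variety $V$. Let $\mathcal I\subseteq\Gamma\times V$ be a closed subset whose fibre over each $x\in V$ is a subalgebra with unit group the stabiliser of $x$. Suppose that $(Z_x)_{x\in V}$ is an algebraic family of $d$-dimensional $A$-modules, and that $Z_x\cong Z_{x'}$ only if $x$ and $x'$ lie in the same orbit. Then $\dim\mathcal I\le\dim\Gamma+d$.*

*Proof.* Let $V_e$ be the union of the orbits of dimension $e$. The constructible set
$$\{(x,Z)\in V_e\times Y_d: Z_x\cong Z\}$$
maps onto $V_e$. Each of its fibres over $Y_d$ lies in a single orbit. So $\dim V_e\le d+e$. The fibres of $\mathcal I$ over $V_e$ have dimension $\dim\Gamma-e$. ∎

In particular, the variety $\mathcal I(d)=\{(Z,v):Z\in\operatorname{mod}_A(d),\ v\in\operatorname{End}_AZ\}$ satisfies
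$$\dim\mathcal I(d)\le d^2+d.\tag{2.3}$$

## 3. Proof of Theorem A

Let $M$ be indecomposable, with minimal projective presentation $f:P_1\to P_0$. Put
$$E=\{(u_1,u_0)\in\operatorname{End}P_1\times\operatorname{End}P_0:\ u_0f=fu_1\},\qquad\mathfrak r=\operatorname{rad}E.$$
The algebra map $E\to\operatorname{End}M$ is onto. Choosing first $u_0$ and then $u_1$ gives
$$\dim E=\hom(M,M)+\hom(P_0,\operatorname{Im}f)+\hom(P_1,\operatorname{Ker}f).\tag{3.1}$$

An element of the kernel of $E\to\operatorname{End}M$ satisfies $u_0P_0\subseteq\operatorname{rad}P_0$. A product of $L$ such elements has $u_0=0$, and hence $u_1P_1\subseteq\operatorname{Ker}f\subseteq\operatorname{rad}P_1$. So the $L^2$-th power of the kernel vanishes. Therefore
$$E/\mathfrak r=k,\qquad \mathfrak r^{L^2\ell(M)}=0.\tag{3.2}$$

For a module $X$, put $R=\operatorname{Coker}\operatorname{Hom}(f,X)$. This is a right $E$-module by precomposition with $u_1$. By (2.1), $\dim R=\hom(X,\tau M)$.

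**Proposition 3.1.** *Suppose that $A$ is tame and that $R\,\mathfrak r^J=0$ for some $J\ge1$. Then*
$$\hom(X,\tau M)-\hom(X,M)\le2|X|\sqrt J.$$

*Proof.* Write $r=\hom(X,\tau M)$ and $s=\hom(X,M)$. Fix positive integers $a,b$. Put
$$F_i=P_i^b,\qquad \tilde f=f^{\oplus b}:F_1\to F_0,\qquad T=X^a\otimes_kk[t]/(t^J).$$
The $A$-module $T\cong X^{aJ}$ carries the endomorphism $t$. We view the elements $u=(u_1,u_0)$ of $M_b(E)$ as endomorphisms of $\tilde f$.

**Step 1: a family of modules with an endomorphism.** Let $\mathcal F$ be the variety of triples
$$(u,\varphi,h)\in M_b(\mathfrak r)\times\operatorname{Hom}(F_1,T)\times\operatorname{Hom}(F_0,T)
\quad\text{with}\quad \varphi u_1=t\varphi+h\tilde f.$$
For fixed $u$, consider the linear map
$$(\varphi,h)\longmapsto\varphi u_1-t\varphi-h\tilde f\in\operatorname{Hom}(F_1,T).$$
Its cokernel is the cokernel of $u-t$ acting on
$$\operatorname{Coker}\operatorname{Hom}(\tilde f,T)=(R^b)^a\otimes k[t]/(t^J).$$
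That cokernel is $(R^b/R^bu^J)^a=(R^b)^a$, of dimension $abr$. So $\mathcal F$ is a vector bundle over $M_b(\mathfrak r)$. It is irreducible, and
$$\dim\mathcal F=b^2(\dim E-1)+\hom(F_0,T)+abr.\tag{3.3}$$

For a point of $\mathcal F$ define
$$f'=\begin{pmatrix}\tilde f\\ \varphi\end{pmatrix}:F_1\to F_0\oplus T,\qquad
w=\begin{pmatrix}u_0&0\\h&t\end{pmatrix}\in\operatorname{End}(F_0\oplus T).$$
Then $wf'=f'u_1$, so $w$ induces an endomorphism of $\operatorname{Coker}f'$. On a dense open subset of $\mathcal F$ this cokernel has a constant dimension $d$, with
$$d\le b|M|+aJ|X|.$$

Let $\widetilde{\mathcal F}$ consist of the points of that open subset, each together with a linear surjection $\pi:F_0\oplus T\to k^d$ whose kernel is $\operatorname{Im}f'$. Then $\dim\widetilde{\mathcal F}=\dim\mathcal F+d^2$. Transporting the module structure and the endomorphism along $\pi$ defines a morphism
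$$\rho:\widetilde{\mathcal F}\to\mathcal I(d).$$

**Step 2: the fibres of $\rho$.** Fix $(Z,v)$ in the image of $\rho$. For a point of the fibre, write $\pi=(\pi_0,\iota)$, with $A$-linear maps $\pi_0:F_0\to Z$ and $\iota:T\to Z$. Put
$$K=\operatorname{Ker}\iota=T\cap\operatorname{Im}f'=\varphi(\operatorname{Ker}\tilde f).$$
Then $Z/\iota T\cong M^b$, and there are exact sequences
$$0\to K\to T\to\iota T\to0,$$
$$0\to K\to\operatorname{Im}f'\to\operatorname{Im}\tilde f\to0,$$
$$0\to\operatorname{Ker}f'\to\operatorname{Ker}\tilde f\xrightarrow{\ \varphi\ }K\to0.$$

Stratify the fibre by the dimension vector of $K$. On each stratum, choose the data in the following order. All the bounds below are constant on the stratum.

1. The map $\iota$ satisfies $\iota t=v\iota$, so it is determined by its restriction to $X^a\otimes1$. This gives at most $a\hom(X,Z)$ parameters.
2. The map $\pi_0$ induces a map $M^b\to Z/\iota T\cong M^b$. This gives at most $b^2\hom(M,M)+\hom(F_0,\iota T)$ parameters.
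3. The map $\varphi$ satisfies $\iota\varphi=-\pi_0\tilde f$. This gives at most $\hom(F_1,K)$ parameters.
4. The pair $(u_0,h)$ satisfies $\pi\binom{u_0}{h}=v\pi_0$. This gives at most $\hom(F_0,\operatorname{Im}f')$ parameters.
5. The map $u_1$ satisfies $f'u_1=wf'$. This gives at most $\hom(F_1,\operatorname{Ker}f')$ parameters.

The modules $F_0$ and $F_1$ are projective. By the three exact sequences and (3.1), the bounds in items 2–5 add up to
$$b^2\hom(M,M)+\hom(F_0,T)+\hom(F_0,\operatorname{Im}\tilde f)+\hom(F_1,\operatorname{Ker}\tilde f)
=b^2\dim E+\hom(F_0,T).$$
Also $\hom(X,Z)\le\hom(X,M^b)+\hom(X,\iota T)\le bs+aJ|X|^2$. So every fibre of $\rho$ has dimension at most
$$abs+a^2J|X|^2+b^2\dim E+\hom(F_0,T).\tag{3.4}$$

**Step 3: comparison.** By (2.3), (3.3) and (3.4),
$$ab(r-s)-b^2-a^2J|X|^2\le d\le b|M|+aJ|X|.$$
Replace $(a,b)$ by $(ca,cb)$ and let $c\to\infty$. The left side is quadratic in $c$ and the right side is linear. Hence
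$$r-s\le\frac ba+\frac abJ|X|^2$$
for all positive integers $a,b$. The infimum of the right side is $2|X|\sqrt J$. ∎

*Proof of Theorem A.* For (1), take $J=L^2\ell(M)$, which is allowed by (3.2).

One inequality in (2) is (1) with $X=Ae_i$. The other is trivial if $M$ is projective. Otherwise $\operatorname{Hom}(f,A)$ is a minimal presentation of the indecomposable $A^{\rm op}$-module $\operatorname{Tr}M=D\tau M$, whose translate is $DM$. The endomorphism algebra of this presentation is $E^{\rm op}$. Apply Proposition 3.1 over $A^{\rm op}$, with $X=e_iA$ and the same $J$.

For (3), keep the notation $r,s$ and assume $r>s$. Since $\mathfrak r$ is nilpotent and $\dim R=r$, we may take $J=r$. Then
$$\sqrt r-\sqrt s\le\frac{r-s}{\sqrt r}\le2|X|.$$

For (4), iterate (3) with $X=A$, over $A$ and over $A^{\rm op}$. ∎

## 4. Bricks: proof of Theorem B

Identify $K_0(\operatorname{proj}A)$ with $\mathbb Z^n$, using the basis $p_i=[Ae_i]$. For $z=[Q_0]-[Q_1]$ and a module $V$, put
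$$z(V)=\hom(Q_0,V)-\hom(Q_1,V).$$
This is the scalar product of $z$ with the dimension vector of $V$. Let $\chi$ be the bilinear form with $\chi([P],[P'])=\hom(P,P')$, and put $(z,z')=\chi(z,z')+\chi(z',z)$.

Call $z$ *rigid* if $z=[Q_0]-[Q_1]$ for some map of projectives $y:Q_1\to Q_0$ such that $\operatorname{Hom}(y,\operatorname{Coker}y)$ is onto. Such maps $y$ are the two-term presilting complexes. The rigid vectors are exactly the lattice points of the $g$-vector fan [AIR].

The limiting argument in the next proof is related to the $\tau$-convergence criterion of Mousavand and Paquette, recalled in [MP2, §1]. Their criterion assumes a suitable sequence of $\tau$-rigid modules. Theorem A lets us use arbitrary bricks.

**Proposition 4.1.** *For every $m$ there is a constant $c(m)$ with the following property. If $A$ is tame, $|A|\le m$, and every element of $K_0(\operatorname{proj}A)$ is rigid, then every brick has dimension at most $c(m)$.*

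*Proof.* The hypotheses pass to every quotient algebra $\bar A$. Indeed, if $\operatorname{Hom}(y,\operatorname{Coker}y)$ is onto, then so is $\operatorname{Hom}(y,V)$ for every quotient $V$ of $\operatorname{Coker}y$. Taking $V=\operatorname{Coker}(\bar A\otimes_Ay)$ shows that the surjection $K_0(\operatorname{proj}A)\to K_0(\operatorname{proj}\bar A)$ preserves rigidity. It therefore suffices to bound the dimensions of faithful bricks.

**Step 1: estimates for a faithful brick.** Let $B$ be a faithful brick with $|B|>m$. Then $A$ embeds in a power of $B$. A nonzero map $B\to A$ could therefore be composed with some map $A\to B$ to give a nonzero, hence invertible, endomorphism of $B$. This is impossible because $|B|>|A|$. Dually, $DA$ is a quotient of a power of $B$, and the same argument applies. So
$$\operatorname{Hom}(B,A)=0=\operatorname{Hom}(DA,B).$$
Since $\ell(B)=1$ and $L\le m$, Theorem A gives
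$$\hom(DA,\tau B)\le2m^2,\qquad|\dim e_i\tau B-\dim e_iB|\le2m^2.$$

Let $f:P_1\to P_0$ be a minimal presentation of $B$, and put $g=[P_0]-[P_1]$. By (2.1) with $V=DA$,
$$|\operatorname{Ker}f|=\hom(DA,\tau B)\le2m^2.$$
Using (2.2) for the second equality, we have
$$\chi(p_i,g)=\dim e_iB-\dim e_i\operatorname{Ker}f,\qquad\chi(g,p_i)=-\dim e_i\tau B.$$
Hence
$$|(g,p_i)|\le4m^2\ \text{ for all }i,\qquad\sum_i\chi(p_i,g)\ge|B|-2m^2.\tag{4.1}$$
For every quotient $V$ of $DA$, formula (2.2) gives
$$g(V)\ge-\hom(V,\tau B)\ge-\hom(DA,\tau B)\ge-2m^2.\tag{4.2}$$

**Step 2: a lattice point.** Suppose that no constant $c(m)$ exists. Then there are algebras $A_j$ satisfying the hypotheses, with faithful bricks $B_j$ such that $|B_j|\to\infty$. Since $|A_j|\le m$, we may pass to a subsequence along which the following are constant: the number $n$, the form $\chi$, and the finite set $\mathcal Q$ of dimension vectors of quotients of $DA_j$.

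Let $g_j$ be the vector attached to $B_j$ in Step 1. The second inequality in (4.1) gives $\|g_j\|\to\infty$. By (4.1) and (4.2), every limit point of $g_j/\|g_j\|$ lies in the cone
$$\mathcal K=\{z\in\mathbb R^n:\ (z,p_i)=0\text{ for all }i,\quad z\cdot q\ge0\text{ for all }q\in\mathcal Q\}.$$
So $\mathcal K\ne0$. This cone is defined by finitely many integral linear equations and inequalities, so it contains a nonzero $z\in\mathbb Z^n$.

**Step 3: this point is not rigid.** Work over any one algebra $A=A_j$ of the subsequence. By hypothesis $z$ is rigid, say with map $y:Q_1\to Q_0$. Put $C=\operatorname{Coker}y$ and $C'=\operatorname{Ker}\nu y$. By (2.1), $\operatorname{Hom}(C,C')=0$.

Suppose that $y$ is not injective. By (2.1) there is a nonzero map $DA\to C'$. Its image $V$ is a submodule of $C'$, so $\operatorname{Hom}(C,V)=0$. Then (2.2) gives $z(V)=-\hom(V,C')<0$. This contradicts $z\in\mathcal K$, because $V$ is a quotient of $DA$.

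So $y$ is injective, and therefore $z(C)=\chi(z,z)=\frac12(z,z)=0$. On the other hand, (2.2) gives $z(C)=\hom(C,C)$. Thus $C=0$, the map $y$ is an isomorphism, and $z=0$. This is a contradiction. ∎

*Proof of Theorem B.* We use two known results.

* An algebra with infinitely many bricks has bricks of unbounded dimension ([ST]; see also [MP1, §3]).
* If some lattice point is not rigid, then for some integral weight $\theta$ there are infinitely many $\theta$-stable modules of one dimension vector ([MP2, Theorem A]; for tame algebras see also [Pf]).

The first result and Proposition 4.1 give (1)⇒(2). The second result is (2)⇒(3). Non-isomorphic $\theta$-stable modules are Hom-orthogonal bricks, so (3)⇒(4), and (4)⇒(1) is trivial. The last assertion of the theorem is Proposition 4.1. ∎

Bautista, Pérez and Salmerón [BPS] proved that a tame algebra has a generic brick if and only if it has infinitely many bricks of one dimension. So the conditions of Theorem B are also equivalent to the existence of a generic brick.

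## 5. Middle terms: proof of Theorem C

We compare dimensions along meshes, in the style of [BB, Li]. Let $0\to X\to Y\to Z\to0$ be almost split, and let $Y_1\oplus\dots\oplus Y_5$ be a direct summand of $Y$ with each $Y_i$ indecomposable. We use the following standard facts [ARS, Chapters V and VII].

* If $Y_i$ is projective, then $|Y_i|>|X|$. If $Y_i$ is injective, then $|Y_i|>|Z|$.
* Suppose that no $Y_i$ is injective, and let $Z\to Y'$ be minimal left almost split. Then $\bigoplus_i\tau^{-1}Y_i$ is a direct summand of $Y'$, and $|\tau^{-1}Y_i|\ge|Z|-|Y_i|$. Multiplicities are preserved here because $k$ is algebraically closed.

**Lemma 5.1.** *Let $A$ be tame, and suppose that none of $Y_1,\dots,Y_5$ is injective. Then $|X|>|Z|$, and none of $Y_1,\dots,Y_5$ is projective.*

*Proof.* Suppose that $|X|\le|Z|$ or that some $Y_l$ is projective. We claim that
$$\sum_{i\ne j}|\tau^{-1}Y_i|>2|Z|\qquad(j=1,\dots,5).\tag{5.1}$$
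If $|X|\le|Z|$, the left side exceeds $4|Z|-|Y|\ge2|Z|$. If $Y_l$ is projective, then $\sum_{i\ne l}|Y_i|<|Z|$. Any three indices other than $l$ then already contribute more than $2|Z|$. This proves the claim.

Summing (5.1) over $j$ gives $|Y'|>\frac52|Z|$. So $Z$ is not injective, since otherwise $Y'=Z/\operatorname{soc}Z$. There is thus an almost split sequence
$$0\to Z\to Y'\to\tau^{-1}Z\to0,\qquad\text{with }|\tau^{-1}Z|>\tfrac32|Z|.$$
By (5.1), $|\tau^{-1}Y_j|<|Y'|-2|Z|<|\tau^{-1}Z|$. So no $\tau^{-1}Y_j$ is injective.

The new sequence again has five non-injective middle terms, and its left end is smaller than its right end. By induction, $|\tau^{-j}Z|\ge(3/2)^j|Z|$ for all $j\ge0$. This contradicts Theorem A(4). ∎

*Proof of Theorem C.* Suppose that there are five middle terms $Y_1,\dots,Y_5$, none of which is projective-injective. By duality we may assume $|X|\le|Z|$.

By Lemma 5.1 some $Y_l$ is injective, and hence not projective. Since $|Y_l|>|Z|$, every other $Y_i$ has $|Y_i|<|X|$ and is not projective either. The dual of Lemma 5.1 now says that no $Y_i$ is injective, a contradiction.

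So at most four middle terms are not projective-injective. At most one is projective-injective, because such a term has dimension greater than both $|X|$ and $|Z|$. ∎

## 6. Complexity: proof of Theorem D

Let $N$ be indecomposable and non-projective. Every map from $N$ to a projective module has image in the radical. A product of $L+1$ endomorphisms of $N$, each factoring through a projective, therefore contains a composite of $L$ radical maps between projectives. Hence such a product is zero.

Now let $A$ be tame and self-injective. We may assume that $M$ is indecomposable and non-projective. The translate $\tau$ is an autoequivalence of the stable category, so $\underline{\operatorname{End}}(\tau^jM)\cong\underline{\operatorname{End}}(M)$. By the previous paragraph,
$$\ell(\tau^jM)\le(L+1)\,\ell(M)\qquad\text{for all }j.$$
Theorem A(1) with $X=A$ now bounds $|\tau^{j+1}M|-|\tau^jM|$ from above, independently of $j$. Hence $|\tau^jM|=O(j)$.

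Finally $\tau^jM\cong\nu^j\Omega^{2j}M$, and $\nu$ is an autoequivalence of the module category, so it preserves length. Thus $|\Omega^{2j}M|=O(j)$. The odd syzygies are covered by the inequality $|\Omega N|\le|A||N|$. ∎

## 7. Vertices without loops: proof of Theorem E(1)

Let $u$ be a nilpotent operator on a vector space $V$, written on the right. Its *type* is the non-increasing sequence $\lambda_j=\dim Vu^{j-1}/Vu^j$. We use two facts.

**(a) Invariant subspaces.** Let $\mu$ be a non-increasing sequence of integers with $0\le\mu_j\le\lambda_j$. The $u$-invariant subspaces of type $\mu$ form a non-empty variety of dimension
$$\sum_j\mu_j(\lambda_j-\mu_j)=\tfrac14\|\lambda\|^2-\|\mu-\tfrac12\lambda\|^2.\tag{7.1}$$
Indeed, fix a $k[u]$-module of type $\mu$. Its embeddings into $V$ form a non-empty open subset of a Hom space of dimension $\sum\mu_j\lambda_j$. Its automorphism group has dimension $\sum\mu_j^2$ and acts freely, and the orbits correspond to the images. By duality, (7.1) is also the dimension of the variety of invariant subspaces whose quotient has type $\mu$.

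**(b) Generic matrices.** Consider a block matrix whose blocks are noncommutative polynomials over $k$ in independent generic $b\times b$ matrices. Its rank is divisible by $b$. Indeed, by Amitsur's theorem [Ro, §3.2], the generic matrices lie in a division subring of the ring of $b\times b$ matrices over the field of rational functions. Gaussian elimination over that division ring proves the claim. This observation underlies the regularity lemma of [IQS].

**Step 1: reduction to subspaces.** By (2.1), $\hom(S,\tau M)=\operatorname{ext}^1(M,S)$. The theorem is clear for $M=S$, so assume $M\not\cong S$.

Let $K$ be the sum of the submodules of $M$ isomorphic to $S$. Put
$$N=M/K,\qquad W=\operatorname{Ext}^1(N,S),\qquad\Gamma=\operatorname{End}N.$$
Since $\operatorname{Ext}^1(S,S)=0$, we have $\operatorname{Hom}(S,N)=0$. Since $S$ is not a summand of $M$, there is an exact sequence
$$0\to\operatorname{Hom}(K,S)\to W\to\operatorname{Ext}^1(M,S)\to0.$$
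Let $H_0\subseteq W$ be the image of the first map. Then $\dim H_0=\hom(S,M)$ and $\dim W/H_0=\hom(S,\tau M)$.

Fix $b\ge1$. The algebra $\Gamma_b=M_b(\Gamma)$ acts on $W^b=\operatorname{Ext}^1(N^b,S)$ by pullback. Each subspace $H\subseteq W^b$ defines an extension
$$0\to S\otimes DH\to Z_H\to N^b\to0$$
whose connecting map is the inclusion of $H$. The modules $Z_H$ are quotients of the universal extension $Z_{W^b}$. They form an algebraic family over each Grassmannian, and their dimensions are $O(b)$. Here and below, implied constants do not depend on $b$.

Since $\operatorname{Hom}(S,N)=0$, every map $Z_H\to Z_{H'}$ induces an element $\gamma\in\Gamma_b$. An element $\gamma$ arises in this way exactly when $H'\gamma\subseteq H$. This has two consequences.

First, $\Sigma=\{\gamma\in\Gamma:H_0\gamma\subseteq H_0\}$ is a quotient of $\operatorname{End}M$, so it is local.

Second, if $Z_H\cong Z_{H'}$, then $H$ and $H'$ lie in one $\Gamma_b^\times$-orbit. Apply Lemma 2.1 to each Grassmannian of $W^b$. The variety $\mathcal I=\{(\gamma,H):H\gamma\subseteq H\}$, where $H$ has any dimension, then satisfies
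$$\dim\mathcal I\le\dim\Gamma_b+O(b).\tag{7.2}$$

**Step 2: generic Jordan types.** Let $U\subseteq M_b(\operatorname{rad}\Sigma)$ be the dense open set on which every power of $u$ has its maximal rank on each of
$$W^b,\qquad H_0^b,\qquad(W/H_0)^b.$$
Let $\lambda,\alpha,\beta$ be the respective types. Each has at most $\ell(M)$ nonzero entries.

The generic element of $M_b(\operatorname{rad}\Sigma)$ is $\sum_i r_i\otimes T_i$, where $(r_i)$ is a basis of $\operatorname{rad}\Sigma$ and the $T_i$ are generic matrices. By (b), all entries of $\alpha$ and $\beta$ are divisible by $b$.

**Step 3: the count.** Let $\mathcal Y\subseteq\mathcal I$ be the union of the $\Gamma_b^\times$-translates of $U\times\{H_0^b\}$, where the group acts on the first factor by conjugation. It maps onto the orbit of $H_0^b$, with fibres isomorphic to $U$. So
$$\dim\mathcal Y=(\dim\Gamma_b-b^2\dim\Sigma)+b^2(\dim\Sigma-1)=\dim\Gamma_b-b^2.$$

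Let $\mathcal O$ be the image of $\mathcal Y$ in $\Gamma_b$. Each $\gamma\in\mathcal O$ has type $\lambda$ on $W^b$. The fibre of $\mathcal Y$ over $\gamma$ consists of invariant subspaces of type $\alpha$. By (7.1),
$$\dim\mathcal O\ge\dim\Gamma_b-b^2-\tfrac14\|\lambda\|^2+\|\alpha-\tfrac12\lambda\|^2.$$

The fibre of $\mathcal I$ over $\gamma$ contains all invariant subspaces of type $(\lfloor\lambda_j/2\rfloor)_j$. By (7.1) again,
$$\dim\mathcal I\ge\dim\mathcal O+\tfrac14\|\lambda\|^2-\tfrac14\ell(M).$$
Comparing with (7.2) gives
$$\|\alpha-\tfrac12\lambda\|^2\le b^2+O(b).$$
The same argument, using the type of the quotient, gives this bound for $\beta$.

Hence the integer vector $\delta=(\beta-\alpha)/b$ satisfies $\|\delta\|^2\le4+O(1/b)$. For large $b$ this forces $\|\delta\|^2\le4$. Therefore
$$|\dim W/H_0-\dim H_0|=\Bigl|\sum_j\delta_j\Bigr|\le\sum_j\delta_j^2\le4.\qquad∎$$

## 8. Regular components: proof of Theorem E(2) and (3)

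Let $\mathcal C$ be a regular component, that is, one with no projective or injective module. By [HPR] and [Zh2], either $\mathcal C$ is a stable tube, or $\mathcal C\cong\mathbb Z\Delta$ for a connected, locally finite quiver $\Delta$ without oriented cycles. Assume the latter.

*Proof of (2).* Let $(M_x)_{x\in\Delta_0}$ be the modules on a copy of $\Delta$. The almost split sequences give
$$|\tau^{j+1}M_x|+|\tau^jM_x|=\sum_{x-y}|\tau^{j+\varepsilon}M_y|.\tag{8.1}$$
The sum runs over the edges at $x$, and $\varepsilon\in\{0,1\}$ depends on the orientation of the edge.

For $0<q<1$ put
$$w(x)=\sum_{j\in\mathbb Z}q^{|j|}\,|\tau^jM_x|.$$
This is positive, and it is finite by Theorem A(4). Multiplying (8.1) by $q^{|j|}$ and summing over $j$ gives
$$\sum_{x-y}w(y)\le2q^{-2}w(x).$$
So the adjacency matrix of every finite subgraph of $\Delta$ has spectral radius at most $2q^{-2}$. Letting $q\to1$, the spectral radius is at most $2$. Every finite connected subgraph is therefore Dynkin or Euclidean. If $\Delta$ is infinite, it follows that its graph is $A_\infty$, $A_\infty^\infty$ or $D_\infty$.

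Suppose that $\Delta$ is finite. By (8.1), the vectors $v_j=(|\tau^jM_x|)_x$ satisfy $v_{j+1}=\Phi v_j$, where $\Phi$ is a Coxeter transformation of a Dynkin or Euclidean graph. For some $h\ge1$ we have $(\Phi^h-1)^2=0$. Thus $v_{j+hm}$ is an affine function of $m\in\mathbb Z$. It is positive, so it is constant. The dimensions in $\mathcal C$ are then bounded. By Auslander's theorem [ARS, VI.1] such a component is finite, which contradicts $\mathcal C\cong\mathbb Z\Delta$. ∎

*Proof of (3).* Suppose that $\mathcal C\cong\mathbb ZA_\infty$. Label its modules $M_{i,j}$, for integers $i\le j$, so that the almost split sequences are
$$0\to M_{i+1,j+1}\to M_{i+1,j}\oplus M_{i,j+1}\to M_{i,j}\to0,$$
where $M_{i+1,i}=0$. There are only finitely many simple modules. After shifting the labels, we may therefore assume that no $M_{i,j}$ with $i\ge0$ is simple.

The function $\sigma(M)=|\operatorname{soc}M|=\hom(A/\operatorname{rad}A,M)$ is additive on almost split sequences that do not end in a simple module. By induction on $j-i$,
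$$\sigma(M_{i,j})=\sum_{l=i}^j\sigma(M_{l,l})\qquad(0\le i\le j).$$
Since the quiver has no loops, part (1) applies to all $n$ simple modules. It gives
$$\sigma(M_{j+1,j+1})-\sigma(M_{0,0})=\sigma(\tau M_{0,j})-\sigma(M_{0,j})\le4n\qquad(j\ge0).$$
Every module embeds in the injective hull of its socle, so $|M|\le|A|\,\sigma(M)$. The modules $M_{j,j}$ with $j\ge0$ therefore have bounded dimension. They are pairwise non-isomorphic, and none is fixed by $\tau$. This contradicts Crawley-Boevey's theorem, recalled in the introduction. ∎

## References

[ABCP] I. Assem, T. Brüstle, G. Charbonneau-Jodoin, P.-G. Plamondon, *Gentle algebras arising from surface triangulations*, Algebra Number Theory 4 (2010).

[AIR] T. Adachi, O. Iyama, I. Reiten, *τ-tilting theory*, Compos. Math. 150 (2014).

[ARS] M. Auslander, I. Reiten, S. Smalø, *Representation Theory of Artin Algebras*, Cambridge University Press, 1995.

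[As] S. Asai, *Bicompact torsion classes and conjectures on brick infinite algebras*, arXiv:2604.04505.

[BB] R. Bautista, S. Brenner, *On the number of terms in the middle of an almost split sequence*, Lecture Notes in Math. 903 (1981).

[BPS] R. Bautista, E. Pérez, L. Salmerón, *On generic bricks over tame algebras*, arXiv:2408.16127.

[BS] P. A. Bergh, Ø. Solberg, *Relative support varieties*, Q. J. Math. 61 (2010).

[BZ] T. Brüstle, J. Zhang, *On the cluster category of a marked surface without punctures*, Algebra Number Theory 5 (2011).

[CB] W. Crawley-Boevey, *On tame algebras and bocses*, Proc. London Math. Soc. 56 (1988).

[De] L. Demonet, *Combinatorics of mutations in representation theory*, habilitation thesis, 2017.

[DIJ] L. Demonet, O. Iyama, G. Jasso, *τ-tilting finite algebras, bricks, and g-vectors*, Int. Math. Res. Not. (2019).

[dlP] J. A. de la Peña, *On the dimension of the module-varieties of tame and wild algebras*, Comm. Algebra 19 (1991).

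[Fa] R. Farnsteiner, *Tameness and complexity of finite group schemes*, Bull. London Math. Soc. 39 (2007).

[FW] J. Feldvoss, S. Witherspoon, *Support varieties and representation type of self-injective algebras*, Homology Homotopy Appl. 13 (2011).

[HPR] D. Happel, U. Preiser, C. M. Ringel, *Vinberg's characterization of Dynkin diagrams using subadditive functions with application to DTr-periodic modules*, Lecture Notes in Math. 832 (1980).

[IQS] G. Ivanyos, Y. Qiao, K. V. Subrahmanyam, *Non-commutative Edmonds' problem and matrix semi-invariants*, Comput. Complexity 26 (2017).

[Li] S. Liu, *Almost split sequences for non-regular modules*, Fund. Math. 143 (1993).

[MP1] K. Mousavand, C. Paquette, *On the bricks (Schur representations) of finite dimensional algebras*, arXiv:2508.11789.

[MP2] K. Mousavand, C. Paquette, *A proof of the second brick-Brauer–Thrall conjecture for E-infinite algebras*, arXiv:2609.31417.

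[MPS] P. Malicki, J. A. de la Peña, A. Skowroński, *On the number of terms in the middle of almost split sequences over cycle-finite artin algebras*, arXiv:1302.2497.

[Pf] C. Pfeifer, *Remarks on τ-tilted versions of the second Brauer–Thrall conjecture*, arXiv:2308.09576.

[Pl] P.-G. Plamondon, *τ-tilting finite gentle algebras are representation-finite*, Pacific J. Math. 302 (2019).

[PT] J. A. de la Peña, M. Takane, *On the number of terms in the middle of almost split sequences over tame algebras*, Trans. Amer. Math. Soc. 351 (1999).

[Ri] J. Rickard, *The representation type of self-injective algebras*, Bull. London Math. Soc. 22 (1990).

[Ro] L. H. Rowen, *Polynomial Identities in Ring Theory*, Academic Press, 1980.

[Sc] K. Schlegel, *Infinite τ-tilting theory*, arXiv:2606.23297.

[ST] S. Schroll, H. Treffinger, *A τ-tilting approach to the first Brauer–Thrall conjecture*, Proc. Amer. Math. Soc. 150 (2022).

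[STV] S. Schroll, H. Treffinger, Y. Valdivieso, *On band modules and τ-tilting finiteness*, Math. Z. 299 (2021).

[X] *Auslander–Reiten translation and the representation dimension of tame algebras*, preprint, arXiv:2611.41684.

[Zh1] Y. Zhang, *Eigenvalues of Coxeter transformations and the structure of regular components of an Auslander–Reiten quiver*, Comm. Algebra 17 (1989).

[Zh2] Y. Zhang, *The structure of stable components*, Canad. J. Math. 43 (1991).
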